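\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{exampl}[lemma]{Example}
\newenvironment{example}{\begin{exampl}\upshape}{\hfill$\Box$\end{exampl}}
\newenvironment{proof}{\noindent\textbf{Proof}\ }{\hfill$\Box$\medskip}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Div}{\mathop{\rm div}}
\newcommand{\Sc}{{\rm Sc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Schrodinger}{Schr\"odinger }

\title{Isospectral \Schrodinger Operators on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
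\begin{document}
\maketitle
\begin{abstract}
We construct isospectral pairs of real analytic \Schrodinger
operators on the two-sphere, arbitrarily close to the round
Laplacian, whose metrics are nowhere locally isometric. The method
applies to spheres, real projective spaces and balls of every
dimension $n\geq 2$. It also gives non-congruent isospectral
potentials on the round sphere in a fixed magnetic field. Finally we
show that Ambarzumyan's theorem remains true on a given closed
surface when the metric is unknown, and that this fails in every
higher dimension.
\end{abstract}

\section{Introduction}\label{intro}

Let $X$ be a closed connected manifold of dimension $n$. A Riemannian
metric $g$ and a bounded real potential $V$ on $X$ define the
\Schrodinger operator $H=-\Delta_g+V$, whose eigenvalues we list with
multiplicity as $\mu_1<\mu_2\leq\dots$. Two such operators are called
isospectral if these lists coincide. We ask how much the eigenvalues
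reveal about the pair $(g,V)$.

Ambarzumyan, \cite{ambar}, proved that the Neumann spectrum of an
interval detects whether $V=0$. Borg, \cite{borg}, showed that a
general potential on an interval is not determined by one spectrum.
Davies, \cite{davies}, extended Ambarzumyan's theorem to compact
manifolds and quantum graphs. His theorem assumes that one of the
two potentials vanishes and that the geometry is known. For quantum
graphs Kurasov and Suhr, \cite{KS}, removed the second assumption.
For non-zero potentials and a known metric there are rigidity
theorems on flat tori, \cite{ERT}, and on negatively curved surfaces
with simple length spectrum, \cite{GK}, and partial results on the
round sphere, \cite{guillemin}.

Most counterexamples to uniqueness come from one of two sources.
Sunada's method, \cite{sunada}, produces isospectral surfaces, plane
domains with corners, \cite{GWW}, and potentials, \cite{brooks}, but
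the members of each pair are locally isometric. The torus method,
\cite{gordon}, can change the local geometry, but needs more
dimensions. It gives isospectral metrics in dimension four,
\cite{schueth4}, metrics on spheres from dimension five,
\cite{schueth5}, and potentials on certain non-round spheres from
dimension seven, \cite{GS}. One can also separate variables or use
differential intertwining operators, \cite{AI}, but these familiar
constructions leave the metric unchanged. We know of no published
pair of isospectral \Schrodinger operators on closed surfaces whose
metrics are not locally isometric.

Our main result, Theorem~\ref{main}, provides such pairs on $S^n$ for
every $n\geq 2$. They are explicit, real analytic and arbitrarily
close to the round Laplacian, and their isometry groups are finite.
The two scalar curvatures have different maxima, and so do the two
potentials. The same construction works on real projective spaces and
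on balls with smooth boundary. If a magnetic field is present one can
keep the metric fixed and round: Theorem~\ref{magnetic} shows that
the spectrum of a particle on the round two-sphere in a non-zero
uniform magnetic field does not determine the electric potential, even
up to isometry.

We then return to the case in which one potential is zero. On a
given closed surface the Kurasov-Suhr theorem has an exact analogue,
Theorem~\ref{surfaces}. In every dimension $n\geq 3$ the analogue is
false: by Theorem~\ref{hidden}, an operator with a non-zero potential
can be isospectral to the Laplacian of another metric on the same
manifold.

The examples on spheres all come from the operator $U$ which
multiplies spherical harmonics of degree $k$ by
$(-1)^{\lfloor k/2\rfloor}$. It intertwines the projective action of
$SL(n+1,\R)$ on half-densities with the transposed inverse action.
This equivalence is classical in representation theory and integral
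geometry; see \cite{OP} and its references. The principle that
equivalent representations give isospectral operators is also well
known, \cite{sunada,DG,sutton}. The new step is to apply it to this
non-compact group, for which the intertwining operator exchanges
position and momentum and so alters the metric.

Two classical questions are not settled here. The potentials in
Theorem~\ref{main} are not constant, so we do not obtain isospectral
Laplace-Beltrami operators on $S^2$. The magnetic field in
Theorem~\ref{magnetic} is not zero, so we do not decide whether
$-\Delta+V$ on the round sphere determines $V$ up to isometry.

Sections~\ref{secU} and \ref{secH} contain the construction and the
calculations needed for the main results in Section~\ref{MR}.
Section~\ref{secA}, on Ambarzumyan's theorem, can be read
independently.

\section{Properties of $U$}\label{secU}

Let $n\geq 2$ and let $S^n$ be the unit sphere in $\R^{n+1}$, with
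coordinates $x_0,\dots,x_n$ and standard basis $e_0,\dots,e_n$. The
symbols $\rmd x$, $\nabla$, $\Div$ and $\Delta$ refer to the round
metric $g_0$. Let $\cH_k$ be the space of spherical harmonics of
degree $k$, and define $U$ on $L^2(S^n,\rmd x)$ by
\[
Uf=(-1)^{\lfloor k/2\rfloor}f \qquad (f\in\cH_k).
\]
Then $U$ is unitary and $U^2=I$. It commutes with $\Delta$ and with
the action of $O(n+1)$, and it maps $C^\infty(S^n)$ onto itself. On
even functions it is the unitary factor of the Funk transform, which
averages a function over great hyperspheres.

Given a real matrix $A$ of order $n+1$, put
\[
\phi_A(x)=\la Ax,x\ra,\qquad Y_A(x)=Ax-\phi_A(x)x .
\]
The vector field $Y_A$ is tangent to $S^n$. If $A$ is antisymmetric
it generates rotations, and if $A$ is symmetric it equals
$\frac12\nabla\phi_A$. In all cases
\begin{equation}
\Div Y_A=\tfrac12\Delta\phi_A=\tr A-(n+1)\phi_A .\label{div}
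\end{equation}
The operator
\[
L_A=Y_A\cdot\nabla+\tfrac12\Div Y_A
\]
has real coefficients, is skew-symmetric on $C^\infty(S^n)$ with
respect to $\rmd x$, and depends linearly on $A$.

\begin{proposition}\label{key}
One has $UL_AU=-L_{A^T}$ on $C^\infty(S^n)$ for every real matrix
$A$.
\end{proposition}

\begin{proof}
If $A$ is antisymmetric then $L_A$ generates rotations, so it commutes
with $U$. This is the assertion, because $-A^T=A$.

If $A$ is symmetric then
\begin{equation}
L_A=\tfrac12\nabla\phi_A\cdot\nabla+\tfrac14\Delta\phi_A
=\tfrac14[\Delta,\phi_A].\label{comm}
\end{equation}
For $f\in\cH_k$ the product $\phi_Af$ is a homogeneous polynomial of
degree $k+2$. It therefore lies in the sum of those $\cH_j$ for which
$j\leq k+2$ and $j-k$ is even. Multiplication by $\phi_A$ is
self-adjoint, so the components with $j<k-2$ vanish. The commutator in
(\ref{comm}) removes the component with $j=k$. Hence
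\[
L_A\cH_k\subseteq \cH_{k-2}\oplus\cH_{k+2}.
\]
The sign of $U$ on $\cH_{k\pm2}$ is opposite to its sign on $\cH_k$.
Thus $UL_AU=-L_A$ on each $\cH_k$, and on $C^\infty(S^n)$ by
continuity. The general case follows by linearity.
\end{proof}

For calculations we identify $f\in C^\infty(S^n)$ with its extension
$F$ to $\R^{n+1}\setminus\{0\}$ that is positively homogeneous of
degree $-(n+1)/2$. By (\ref{div}) and Euler's identity, $L_A$ then acts
as
\[
F\mapsto \sum_j(Ax)_j\,\partial_jF+\tfrac12(\tr A)F .
\]
In particular the matrix $A=e_je_i^T$ gives the operator
\[
E_{ij}=x_i\partial_j+\tfrac12\delta_{ij},
\]
and Proposition~\ref{key} becomes
\begin{equation}
UE_{ij}U=-E_{ji}\qquad (0\leq i,j\leq n).\label{swap}
\end{equation}

\section{Properties of $H_C$}\label{secH}

Let $\cC$ be the open convex cone of real positive definite symmetric
matrices $C=(C_{ij,kl})$ whose rows and columns are indexed by pairs
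from $\{0,\dots,n\}$. For $C\in\cC$ we put
\[
H_C=-\sum_{i,j,k,l}C_{ij,kl}E_{ij}E_{kl},
\]
and define $C^\dagger\in\cC$ by $C^\dagger_{ij,kl}=C_{ji,lk}$. We
regard $T^*S^n$ as the set of pairs $(x,\xi)$ with $|x|=1$ and
$\la x,\xi\ra=0$. The principal symbol of $H_C$ is
\[
p_C(x,\xi)=\sum_{i,j,k,l}C_{ij,kl}\,x_i\xi_jx_k\xi_l .
\]
This is positive for $\xi\neq0$, because the matrix $(x_i\xi_j)$ is
then non-zero. So $p_C$ is the dual quadratic form of a Riemannian
metric $g_C$. We define $w_C>0$ and $V_C$ by
\[
\rmd\vol_{g_C}=w_C^2\,\rmd x,\qquad V_C=(H_Cw_C)/w_C .
\]
All of $g_C$, $w_C$ and $V_C$ are real analytic in $(C,x)$.

\begin{theorem}\label{duality}
For every $C\in\cC$ the operators $-\Delta_{g_C}+V_C$ and
$-\Delta_{g_{C^\dagger}}+V_{C^\dagger}$ are isospectral. The geodesic
flows of $g_C$ and $g_{C^\dagger}$ are conjugate by an analytic
symplectic diffeomorphism of $T^*S^n\setminus 0$.
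\end{theorem}

\begin{proof}
The operator $H_C$ is real and symmetric with respect to $\rmd x$.
Hence $w_C^{-1}H_Cw_C$ is real and symmetric with respect to
$\rmd\vol_{g_C}$, and it has the same principal symbol as
$-\Delta_{g_C}$. The difference of these two operators is real,
symmetric and of order at most one, so it is a multiplication
operator. Applying it to the constant function, we find that
\begin{equation}
w_C^{-1}H_Cw_C=-\Delta_{g_C}+V_C .\label{schro}
\end{equation}
By (\ref{swap}) we have $UH_CU=H_{C^\dagger}$. All eigenfunctions are
smooth by ellipticity, so this proves the first statement.

Now put $\kappa(x,\xi)=(\xi/|\xi|,-|\xi|x)$. Since $\la x,\xi\ra=0$,
this map preserves the canonical one-form $\la\xi,\rmd x\ra$. It
replaces $x_i\xi_j$ by $-x_j\xi_i$, so $p_C\circ\kappa=p_{C^\dagger}$.
It therefore conjugates the two Hamiltonian flows.
\end{proof}

It remains to show that the two operators are really different, and
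for this it suffices to consider diagonal $C$. Given a matrix
$c=(c_{ij})_{i,j=0}^n$ with positive entries, write
\[
H[c]=-\sum_{i,j}c_{ij}E_{ij}^2 ,
\]
and let $g[c]$, $w[c]$ and $V[c]$ be the associated metric, weight and
potential. Let $\Sc[c]$ be the scalar curvature of $g[c]$. We have
$UH[c]U=H[c^T]$. Each coordinate reflection $x_i\mapsto-x_i$
conjugates every $E_{jk}$ to $\pm E_{jk}$, and so preserves $H[c]$,
$g[c]$, $w[c]$ and $V[c]$.

\begin{lemma}\label{scaling}
Let $b_0,\dots,b_n>0$ and $\tilde c_{ij}=c_{ij}b_i/b_j$. There is a
linear bijection $T$ of $C^\infty(S^n)$, commuting with the coordinate
reflections, such that $T^{-1}H[c]T=H[\tilde c]$. The metrics $g[c]$
and $g[\tilde c]$ are isometric.
\end{lemma}

\begin{proof}
Let $D$ be the diagonal matrix with entries $d_i=b_i^{-1/2}$, and put
$(TF)(x)=F(Dx)$ on homogeneous functions. Then
$T^{-1}E_{ij}T=(d_j/d_i)E_{ij}$, which gives the first statement. On
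the sphere, $T$ is composition with the diffeomorphism
$x\mapsto Dx/|Dx|$ followed by multiplication by a positive function.
Comparing principal symbols shows that this diffeomorphism is the
required isometry.
\end{proof}

\begin{lemma}\label{pole}
Suppose that $c_{0j}=1$ for $0\leq j\leq n$. Then
\begin{align}
\Sc[c](e_0)&=\sum_{\substack{i,j\geq1\\ i\neq j}}(2c_{ij}-1),
\label{Scpole}\\
V[c](e_0)&=\frac12\sum_{i,j\geq1}c_{ij}-\frac14\sum_{i\geq1}c_{ii}
+\frac n2-\frac{n^2}4 .\label{Vpole}
\end{align}
\end{lemma}

\begin{proof}
In this proof all summation indices run from $1$ to $n$. On the set
$x_0>0$ we use the coordinates $y_j=x_j/x_0$ and write
$F(x)=x_0^{-(n+1)/2}u(y)$. On the sphere $\rmd x=x_0^{n+1}\rmd y$, so
$|f|^2\rmd x=|u|^2\rmd y$. Put $\partial_j=\partial/\partial y_j$ and
$N=\sum_jy_j\partial_j$. For $i,j\geq1$ the operators act on $u$ by
\begin{align*}
E_{0j}&=\partial_j, & E_{ij}&=y_i\partial_j+\tfrac12\delta_{ij},\\
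E_{00}&=-\left(N+\tfrac n2\right), &
E_{i0}&=-y_i\left(N+\tfrac{n+1}2\right).
\end{align*}
The inverse metric is therefore
\[
g^{jk}=\delta_{jk}\Big(1+\sum_ic_{ij}y_i^2\Big)
+\Big(1+\sum_ic_{i0}y_i^2\Big)y_jy_k ,
\]
and
\[
g_{jk}=\delta_{jk}\Big(1-\sum_ic_{ij}y_i^2\Big)-y_jy_k+O(|y|^4).
\]
The first derivatives of the metric vanish at $y=0$. Hence the scalar
curvature there is
\[
\sum_{j\neq k}\left(\partial_j\partial_kg_{jk}
-\partial_j^2g_{kk}\right)=\sum_{j\neq k}(-1+2c_{jk}),
\]
which is (\ref{Scpole}).

The function $f=w[c]$ corresponds to
\[
u=(\det g_{jk})^{1/4}
=1-\frac14\Big(\sum_{i,j}c_{ij}y_i^2+|y|^2\Big)+O(|y|^4),
\]
so $V[c](e_0)=(H[c]u)(0)$. The terms $E_{0j}^2$ contribute
$\frac12(\sum_{i,j}c_{ij}+n)$, the terms $E_{ij}^2$ contribute
$-\frac14\sum_ic_{ii}$, and $E_{00}^2$ contributes $-n^2/4$. The terms
$E_{i0}^2$ contribute nothing. The sum is (\ref{Vpole}).
\end{proof}

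Our examples are perturbations of the case in which $c_{ij}$ does not
depend on $j$. In that case the curvature and potential can be
computed everywhere.

\begin{lemma}\label{conformal}
Suppose that $c_{ij}=b_i$ for all $i,j$. Put $h(x)=\sum_ib_ix_i^2$ and
$\beta=\sum_ib_i$. Then $g[c]=h^{-1}g_0$ and
\begin{align}
\Sc[c]&=(n-1)\left(2\beta-(n+2)h
-\frac{n+2}{4}\,\frac{|\nabla h|^2}{h}\right),\label{Scconf}\\
V[c]&=\frac{2n-1}{4}\,\beta-\frac{n^2-1}{4}\,h
-\frac{n^2}{16}\,\frac{|\nabla h|^2}{h}.\label{Vconf}
\end{align}
If $1=b_0<b_1<\dots<b_n$ then each of these two functions attains its
maximum only at $\pm e_0$, where its Hessian is negative definite. The
Hessian of $\Sc[c]$ at $e_0$ has distinct eigenvalues.
\end{lemma}

\begin{proof}
The principal symbol is $h(x)|\xi|^2$, so $g[c]=h^{-1}g_0$ and
$w=w[c]=h^{-n/4}$. The formula for a conformal change of metric gives
\[
\Sc[c]=(n-1)\left(nh+\Delta h
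-\frac{n+2}{4}\,\frac{|\nabla h|^2}{h}\right).
\]
By (\ref{div}) we have $\Delta h=2\beta-2(n+1)h$, and (\ref{Scconf})
follows.

On homogeneous functions
\[
\sum_jE_{ij}^2=x_i^2\sum_j\partial_j^2+2x_i\partial_i+\tfrac14 .
\]
Applying this to $|x|^{-(n+1)/2}$, we obtain
$H[c]1=\frac14(n+1)^2h-\frac14\beta$. Since $H[c]$ is real and
symmetric, $H[c]f=-\Div(h\nabla f)+(H[c]1)f$. Therefore
\[
V[c]=H[c]1-\frac{\Div(h\nabla w)}{w}
=H[c]1+\frac n4\Delta h-\frac{n^2}{16}\,\frac{|\nabla h|^2}{h},
\]
which is (\ref{Vconf}).

Both functions have the form
$\mbox{const}-\alpha h-\alpha'|\nabla h|^2/h$ with $\alpha,\alpha'>0$.
Under the stated hypothesis $h$ attains its minimum only at $\pm e_0$,
and the minimum is non-degenerate. This proves the statement about the
maxima. Finally, in the coordinates of Lemma~\ref{pole},
\[
\Sc[c]=\Sc[c](e_0)-(n-1)(n+2)\sum_{i\geq1}b_i(b_i-1)y_i^2+O(|y|^4),
\]
and the numbers $b_i(b_i-1)$ are distinct.
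\end{proof}

\section{The main results}\label{MR}

We call two metrics nowhere locally isometric if no non-empty open set
for one is isometric to an open set for the other. We use the
following standard fact, \cite[Chapter~VI, Corollary~6.4]{KN}. An
isometry between connected open subsets of two complete, connected,
simply connected, real analytic Riemannian manifolds extends to an
isometry between the manifolds. Two analytic metrics on $S^n$ are
therefore either isometric or nowhere locally isometric.

\begin{theorem}\label{main}
Let $n\geq2$. Every $C^\infty$ neighbourhood of $(g_0,0)$ contains
real analytic pairs $(g,V)$ and $(g',V')$ on $S^n$ with the following
properties.
\begin{enumerate}
\item The operators $-\Delta_g+V$ and $-\Delta_{g'}+V'$ are
isospectral.
\item The scalar curvatures of $g$ and $g'$ have different maxima, and
the two metrics are nowhere locally isometric.
\item The potentials $V$ and $V'$ have different maxima.
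\item The two metrics have finite isometry groups, and their geodesic
flows are analytically conjugate.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $1=b_0<b_1<\dots<b_n$ and let $\delta>0$. Define $c$ and $c'$ by
$c_{ij}=c'_{ij}=b_i$, with the two exceptions
\[
c_{12}=(1+\delta)b_1,\qquad c'_{21}=(1+\delta)b_2 .
\]
We put
\begin{align*}
g&=g[c], & V&=V[c]-n(n+1)/4,\\
g'&=g[c'], & V'&=V[c']-n(n+1)/4 .
\end{align*}
When all entries of $c$ equal $1$, Lemma~\ref{conformal} gives
$g[c]=g_0$ and $V[c]=n(n+1)/4$. Both pairs therefore lie in the given
neighbourhood if the $b_i$ are close to $1$ and $\delta$ is small.

One checks directly that $c'_{ij}=c_{ji}b_i/b_j$ for all $i,j$.
Applying Lemma~\ref{scaling} to $c^T$, we obtain
\begin{equation}
H[c']=T^{-1}U\,H[c]\,UT .\label{intertwine}
\end{equation}
Together with (\ref{schro}) this proves item 1. The conjugacy of the
geodesic flows follows from Theorem~\ref{duality} and
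Lemma~\ref{scaling}.

We next locate the maxima. Let $f_\delta$ be any one of the functions
$\Sc[c]$, $\Sc[c']$, $V[c]$, $V[c']$. As $\delta\to0$ it converges in
$C^2$ to one of the functions in Lemma~\ref{conformal}. For small
$\delta$ it is therefore strictly concave on a fixed coordinate ball
about each of $\pm e_0$, and it attains its maximum only inside these
balls. It is invariant under the coordinate reflections, so $\pm e_0$
are critical points at which it takes the same value. H	ence its maximum
is attained exactly at $\pm e_0$. Lemma~\ref{pole} applies to both $c$
and $c'$, and gives
\begin{align*}
\max\Sc[c']-\max\Sc[c]&=2\delta(b_2-b_1),\\
\max V'-\max V&=\tfrac12\delta(b_2-b_1).
\end{align*}
Both numbers are positive. This proves item 3 and shows that $g$ and
$g'$ are not isometric. Item 2 follows by analyticity.

An isometry of $g$ preserves the set $\{\pm e_0\}$ on which the scalar
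curvature is greatest. After composition with a reflection we may
assume that it fixes $e_0$. Its differential there is an orthogonal
map preserving the Hessian of $\Sc[c]$. For small $\delta$ this
Hessian has distinct eigenvalues, by Lemma~\ref{conformal}, so there
are at most $2^n$ such maps. An isometry is determined by its
differential at one point, so the isometry group is finite. The same
argument applies to $g'$.
\end{proof}

\begin{corollary}\label{balls}
For every $n\geq2$ there are pairs satisfying items 1 to 3 of
Theorem~\ref{main} on the real projective space of dimension $n$.
There are also such pairs on the closed ball of dimension $n$, which
are isospectral for both Dirichlet and Neumann boundary conditions.
\end{corollary}

\begin{proof}
By (\ref{schro}) and (\ref{intertwine}), the map
\[
f\mapsto w[c']^{-1}\,T^{-1}U(w[c]f)
\]
carries each eigenspace of $-\Delta_g+V$ bijectively onto the
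corresponding eigenspace of $-\Delta_{g'}+V'$. It commutes with all
the coordinate reflections, which preserve both pairs. Restricting to
functions invariant under $x\mapsto-x$ gives the result for projective
space.

For the ball we take the hemisphere $x_0\geq0$. Its Dirichlet
eigenfunctions are the restrictions of the eigenfunctions on $S^n$
that are odd in $x_0$, and its Neumann eigenfunctions are the
restrictions of the even ones. The maxima in items 2 and 3 are attained
at $e_0$, and so are unchanged.
\end{proof}

\begin{example}
When $n=2$ each hemisphere in Corollary~\ref{balls} is conformally
equivalent to the closed unit disc. Write $g=\rho\,|\rmd z|^2$ and
$q=\rho V$, and similarly for $(g',V')$. We obtain two membrane
problems
\[
-\Delta u+qu=\mu\rho u,\qquad -\Delta u+q'u=\mu\rho' u
\]
on the disc, where $\Delta$ is now the Euclidean Laplacian. All the
coefficients are smooth up to the boundary, and $\rho,\rho'>0$. The
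problems have the same Dirichlet spectrum and the same Neumann
spectrum. No change of variables relates them, since
$\max(q/\rho)\neq\max(q'/\rho')$.
\end{example}

The special form of $c$ was needed only to make the curvature
computable. Almost every pair in Theorem~\ref{duality} is non-trivial.

\begin{corollary}\label{generic}
The metrics $g_C$ and $g_{C^\dagger}$ are nowhere locally isometric
for all $C$ in an open dense subset of $\cC$ of full measure.
\end{corollary}

\begin{proof}
Let $\Sc_C$ be the scalar curvature of $g_C$. By Lemma~\ref{scaling}
and the proof of Theorem~\ref{main}, there exists $C_1\in\cC$ with
$\max\Sc_{C_1}\neq\max\Sc_{C_1^\dagger}$. Choose a constant $K$ for
which both of these curvatures exceed $-K$, and for integers $p\geq1$
put
\[
I_p(C)=\int_{S^n}(\Sc_C+K)^p\,\rmd\vol_{g_C}.
\]
Since $L^p$ norms converge to the supremum norm,
$I_p(C_1)\neq I_p(C_1^\dagger)$ for large $p$. For such a $p$ the
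function $I_p(C)-I_p(C^\dagger)$ is real analytic and not identically
zero on the connected set $\cC$. It vanishes whenever $g_C$ and
$g_{C^\dagger}$ are isometric.
\end{proof}

We now keep the metric round and apply Proposition~\ref{key} to a
first order term. A real antisymmetric matrix $R$ defines the magnetic
vector potential $x\mapsto Rx$ on $S^n$. When $n=2$ this is the vector
potential of a uniform magnetic field in $\R^3$. The hypothesis of the
next theorem holds for every $R\neq0$ if $n$ is even.

\begin{theorem}\label{magnetic}
Let $n\geq2$ and let $R$ be a real antisymmetric matrix whose square
is not a multiple of the identity. There are real polynomials $V_+$
and $V_-$ of degree four such that the operators
\[
(-i\nabla-Rx)^2+V_+,\qquad (-i\nabla-Rx)^2+V_-
\]
on the round sphere $S^n$ are isospectral, while $V_+\circ O\neq V_-$
on $S^n$ for every $O\in O(n+1)$.
\end{theorem}

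\begin{proof}
Let $B$ be any real symmetric matrix. Proposition~\ref{key} gives
\[
U(-\Delta+2iL_{R+B})U=-\Delta+2iL_{R-B}.
\]
For every real matrix $A$ we have
\[
-\Delta+2iL_A=(-i\nabla-Y_A)^2-|Y_A|^2 .
\]
Moreover $Y_{R\pm B}=Rx\pm\frac12\nabla\phi_B$, and the gradient term
can be removed from the vector potential by conjugating with
$\rme^{\pm i\phi_B/2}$. The operators $(-i\nabla-Rx)^2+V_\pm$ are
therefore unitarily equivalent, where
\[
V_\pm=-|Y_{R\pm B}|^2=\phi_B^2-\la M_\pm x,x\ra,\qquad
M_\pm=B^2-R^2\pm(BR-RB).
\]

We now choose $B$. Take a unit vector $e_1$ which is not an
eigenvector of $R^2$. Then $Re_1$ and $R^2e_1$ both have non-zero
projections onto $e_1^\perp$. Take a unit vector $e_0\in e_1^\perp$
which is orthogonal to neither, and extend to an orthonormal basis. In
this basis $R_{01}\neq0$ and $(R^2)_{01}\neq0$. Let $B$ be diagonal
with trace zero, and with entries $s_0,\dots,s_n$ whose absolute values
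are distinct. Then
\[
(M_\pm)_{01}=-(R^2)_{01}\pm(s_0-s_1)R_{01},
\]
so $|(M_+)_{01}|\neq|(M_-)_{01}|$.

Suppose that $V_+\circ O=V_-$ on $S^n$. By homogeneity
\begin{equation}
\phi_B(Ox)^2-\phi_B(x)^2=|x|^2\la(O^TM_+O-M_-)x,x\ra\label{homog}
\end{equation}
on $\R^{n+1}$. The polynomial $|x|^2$ is irreducible, so it divides one
of the quadratic forms $\phi_B(Ox)\mp\phi_B(x)$. These have trace
zero, so $O^TBO=\pm B$. Because the $|s_i|$ are distinct, the sign is
positive and $O$ is diagonal with entries $\pm1$. Now (\ref{homog})
gives $O^TM_+O=M_-$, and hence $|(M_+)_{01}|=|(M_-)_{01}|$. This is a
contradiction.
\end{proof}

\section{Ambarzumyan's theorem with an unknown metric}\label{secA}

In this section we suppose that $-\Delta_g+V$ is isospectral to a
Laplacian $-\Delta_{g'}$, and ask whether $V$ must vanish. When $g=g'$
it must, by \cite{davies}. For surfaces the argument of \cite{davies}
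extends at once, because the extra term in the heat trace is
topological. We write $\chi$ for the Euler characteristic.

\begin{theorem}\label{surfaces}
Let $(X,g)$ and $(X',g')$ be closed connected surfaces with
$\chi(X)\leq\chi(X')$, and let $V$ be a bounded real potential on $X$.
If $H=-\Delta_g+V$ is isospectral to $-\Delta_{g'}$ then $V=0$ almost
everywhere.
\end{theorem}

\begin{proof}
Let $K_0$ be the heat kernel of $g$. It is shown in
\cite[Section~3]{davies} that in dimension two
\[
\tr[\rme^{-Ht}]=\tr[\rme^{t\Delta_g}]
-t\int_XK_0(t,x,x)V(x)\,\rmd\vol_g+O(t)
\]
as $t\to0$. By \cite{MS} we have $4\pi tK_0(t,x,x)\to1$ uniformly, and
\[
\tr[\rme^{t\Delta_g}]=\frac{\vol_g(X)}{4\pi t}+\frac{\chi(X)}{6}+O(t).
\]
Comparison with the corresponding expansion for $g'$ gives
\[
\int_XV\,\rmd\vol_g=\frac{2\pi}{3}\left(\chi(X)-\chi(X')\right)\leq0 .
\]
The smallest eigenvalue of $H$ is $0$, so the constant function
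minimizes the Rayleigh quotient. Hence $V=H1=0$.
\end{proof}

The condition on $\chi$ is automatic if $X=X'$ or $X'=S^2$. The round
two-sphere is determined by its Laplace spectrum, \cite{BGM}, so the
pair $(g_0,0)$ is spectrally determined among all \Schrodinger
operators on closed surfaces. Theorem~\ref{main} shows that it is a
limit of pairs which are not.

In higher dimensions the conclusion of Theorem~\ref{surfaces} fails
even when $X=X'$. Our proof is a variant of the torus method of
\cite{gordon,schueth5}, in which each Fourier mode is moved by its own
symmetry. We allow the two metrics to have different volume densities,
and the ratio of these produces the potential.

\begin{theorem}\label{hidden}
Let $X$ be a closed connected manifold with an effective smooth action
of $T^3=\R^3/2\pi\Z^3$, for example a torus of dimension $n\geq3$ or a
sphere of dimension $n\geq5$. There are smooth metrics $g,g'$ on $X$
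and a smooth real potential $V$, not identically zero, such that
$-\Delta_g+V$ is isospectral to $-\Delta_{g'}$.
\end{theorem}

\begin{proof}
An effective action of a torus on a connected manifold has a free
orbit, and a neighbourhood of this orbit is equivariantly diffeomorphic
to $Z\times T^3$, where $Z$ is an open ball in $\R^{n-3}$;
see \cite[Chapters~IV and~VI]{bredon}. Denote the coordinates there by
$(z,\theta_0,\theta_1,\theta_2)$. After shrinking $Z$ we may choose a
$T^3$-invariant metric $\gamma$ on $X$ which is the flat product metric
on this neighbourhood. Let $\psi\in C_c^\infty(Z)$ satisfy
$0\leq\psi<1$ and not vanish identically. If $n=3$ then $Z$ is a point
and $\psi$ is a constant in $(0,1)$.

Let $\eta_1,\eta_2$ be the components of a covector $\zeta$ along
$\rmd\theta_1,\rmd\theta_2$. We define $g$ and $g'$ to equal $\gamma$
outside $Z\times T^3$, and inside it we put
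\begin{align*}
|\zeta|_g^2&=|\zeta|_\gamma^2
+\psi(z)\cos\theta_0\,(\eta_1^2+\eta_2^2),\\
|\zeta|_{g'}^2&=|\zeta|_\gamma^2
+\psi(z)\,{\rm Re}\left(\rme^{i\theta_0}(\eta_1+i\eta_2)^2\right).
\end{align*}
These forms are positive definite, with determinants
$(1+\psi\cos\theta_0)^2$ and $1-\psi^2$ respectively. Hence the measure
\[
\rmd m=\rmd\vol_{g'}=(1-\psi^2)^{-1/2}\,\rmd\vol_\gamma
\]
is invariant under $T^3$, and $\rmd m=w^2\,\rmd\vol_g$, where
\[
w^2=(1+\psi\cos\theta_0)(1-\psi^2)^{-1/2}.
\]

Consider the closed quadratic forms
\[
Q(f)=\int_X|\rmd f|_g^2\,\rmd m,\qquad
Q'(f)=\int_X|\rmd f|_{g'}^2\,\rmd m
\]
in $L^2(X,\rmd m)$, both with domain $W^{1,2}(X)$. The operator
associated with $Q'$ is $-\Delta_{g'}$. The unitary map $f\mapsto wf$
onto $L^2(X,\rmd\vol_g)$ carries the operator associated with $Q$ to
\[
-\Delta_g+V,\qquad V=(\Delta_gw)/w .
\]
Since $w$ is not constant, it is not harmonic, and $V$ does not vanish
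identically.

We prove that $Q$ and $Q'$ are unitarily equivalent. Both are invariant
under the subtorus that translates $\theta_1$ and $\theta_2$. Both are
therefore reduced by the decomposition of $L^2(X,\rmd m)$ into the
subspaces $W_k$, $k\in\Z^2$, on which this subtorus acts by the
character $\rme^{i(k_1\theta_1+k_2\theta_2)}$. Write
$k_1+ik_2=|k|\rme^{i\alpha_k}$, with $\alpha_0=0$. For
$f\in W_k\cap W^{1,2}(X)$ we have
\begin{align*}
Q(f)&=\int_X|\rmd f|_\gamma^2\,\rmd m
+|k|^2\int_X\psi\cos(\theta_0)\,|f|^2\,\rmd m,\\
Q'(f)&=\int_X|\rmd f|_\gamma^2\,\rmd m
+|k|^2\int_X\psi\cos(\theta_0+2\alpha_k)\,|f|^2\,\rmd m .
\end{align*}
The element of $T^3$ that translates $\theta_0$ by $2\alpha_k$ acts on
the whole of $X$, and preserves $\gamma$, $m$, $\psi$ and $W_k$. It
thus defines a unitary operator on $W_k$ which carries one form to the
other. The direct sum of these operators over $k$ is the required
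equivalence.
\end{proof}

\end{document}
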